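\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,graphicx}
\usepackage{algorithm,algpseudocode}

\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\Descend}{\operatorname{\tt Descend}}
\newcommand{\Refine}{\operatorname{\tt Refine}}
\newcommand{\AdaReg}{\operatorname{\tt AdaReg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal first-order methods for geodesically convex optimization: Adaptive regularization and matching lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

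\begin{document}
\maketitle

\begin{abstract}
Given a bound on the initial optimality gap, a point where the gradient of a smooth function on a Euclidean space has norm at most $\ep$ costs $\Theta(\ep^{-1})$ oracle calls in the convex case and $\Theta(\ep^{-2})$ in the nonconvex case. We show that the cost is $\Theta(\ep^{-3/2})$ for geodesically convex functions on Hadamard manifolds with bounded negative curvature, and we determine its dependence on the smoothness, the gap and the curvature up to absolute constants. The upper bound is attained by an adaptive regularization method that knows neither the gap nor the curvature. The lower bound holds for all deterministic first-order methods on hyperbolic spaces. The same construction shows that the curvature penalty multiplies the Euclidean complexity of minimizing smooth, strongly convex, and Lipschitz functions. This answers the question left open by Criscitiello and Boumal in these three settings.

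\medskip\noindent
\textbf{Keywords:} geodesically convex optimization; Hadamard manifolds; gradient norm; adaptive regularization; lower complexity bounds

\medskip\noindent
\textbf{Mathematics Subject Classification:} 90C25; 90C60; 68Q25
\end{abstract}

\section{Introduction}

Geodesically convex optimization covers problems such as robust covariance estimation and operator and tensor scaling. These are posed on Hadamard manifolds, that is, complete simply connected manifolds of nonpositive curvature. If the sectional curvature is at least $-k^2$ and a minimizer lies within distance $D$, the known bounds for first-order methods exceed their Euclidean counterparts by powers of
\[
\zeta:=1+kD .
\]
The subgradient method loses a factor $\zeta$ \cite{ZS16}. For smooth problems, the best bounds obtained from accelerated methods \cite{KY22,MP23} lose a factor $\sqrt\zeta$ and logarithmic factors; see the comparison in \cite{CB23}.

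Whether these losses are necessary has been open. Hamilton and Moitra \cite{HM21} proved that nearly $\zeta$ calls are needed with a noisy oracle, and Criscitiello and Boumal \cite{CB22} removed the noise. The strongest general lower bounds known to us are those of \cite{CB23}, and they do not exceed the \emph{sum} of $\zeta$ and the Euclidean complexity. That paper conjectures that the optimal bounds are larger. It proves the product form for Lipschitz functions and a restricted class of methods.

Our main optimality measure is the gradient norm. It is observable, and it is the actual target in scaling problems \cite{BFG19}, where a minimizer may be very distant or may not exist. In Euclidean spaces, Nesterov \cite{Nes12} made the gradient small by applying an accelerated method to a regularized function. Ito and Fukuda \cite{IF21} showed that the regularization parameter need not be known: one guesses it, checks the resulting gradient, and corrects the guess geometrically. The remaining logarithmic factor was removed in \cite{LOZ23}, and $\ell_p$ spaces are treated in \cite{PSM26,YY26}.

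We use the guess-and-check idea of \cite{IF21} to find the scale at which a curved space still allows acceleration. For $L$-smooth geodesically convex functions with initial gap at most $\Delta$, we prove that the complexity of reaching $\norm{\nabla f(x)}\le\ep$ is
\begin{equation}\label{main}
\Theta\left(\frac{\sqrt{L\Delta}}{\ep}+\frac{\Delta}{\ep^2}\sqrt{L\min\{L,k\ep\}}\right)
\end{equation}
(Corollary~\ref{cor:tight}). This interpolates between the Euclidean convex complexity and the complexity of gradient descent. For fixed $k>0$ it has order $\ep^{-3/2}$. Our method uses only $L$ and $\ep$.

If $\Delta$ and $k$ are known, the upper bound follows up to logarithmic factors from one regularization and the accelerated methods cited above. On the algorithmic side, our contribution is to remove both the logarithms and this knowledge. Our lower bounds improve the earlier ones by polynomial factors. They also apply to the functional residual, as summarized in Table~\ref{tab}.

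\begin{table}[tbh]
\caption{\small The factor by which curvature multiplies the Euclidean complexity. Each factor is shown to be necessary in Theorem~\ref{thm:lower}, under the conditions stated there.}\label{tab}
\resizebox{\textwidth}{!}{
\begin{tabular}{l|c|c|c|c}
\hline
Problem class & Target & Euclidean & Factor & Upper bound\\\hline\hline
$L$-smooth, gap $\le\Delta$ & $\norm{\nabla f}\le\ep$ & $\sqrt{L\Delta}/\ep$ & $\sqrt{1+k\Delta/\ep}$ & Theorem~\ref{thm:upper}\\
$L$-smooth, sublevel radius $\le D$ & $\norm{\nabla f}\le\ep$ or $f-f^*\le\ep D$ & $\sqrt{LD/\ep}$ & $\sqrt\zeta$ & Corollary~\ref{cor:restart}\\
$\mu$-strongly convex, $L$-smooth on a ball & $f-f^*\le\mu D^2$ & $\sqrt{L/\mu}$ & $\sqrt\zeta$ & known up to logarithms \cite{CB23}\\
$M$-Lipschitz & $f-f^*\le\ep D$ & $M^2/\ep^2$ & $\zeta$ & \cite{ZS16}\\\hline
\end{tabular}}
\end{table}

Several other ingredients are borrowed. The reduction to balls of radius about $1/k$ appears in \cite{Mar22,MP23}, and momentum carried by parallel transport appears in \cite{KY22}. Accumulating regularizers of increasing strength is due to Allen-Zhu \cite{All18}, and we schedule them as in \cite{LOZ23}. The lower bounds use a variant of Nesterov's chain \cite{Nes04} and the resisting oracle of \cite{NY83}. The new step there is to lift the chain to a convex function on hyperbolic space, in such a way that a Euclidean linear convergence rate becomes a limit on the distance gained per call.

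Section~\ref{sec:pre} gives the geometric estimates and states the lower bounds. Section~\ref{sec:local} develops a local accelerated method and applies it to regularized functions. Section~\ref{sec:ada} presents the adaptive method and its restarted version. The lower bounds are proved in Section~\ref{sec:lower}, and Section~\ref{sec:conc} concludes.

\section{Preliminaries}\label{sec:pre}

Let $\MM$ be a Hadamard manifold with sectional curvature in $[-k^2,0]$. We write $d$ for its distance, $B(x,r)$ for closed balls, $\exp_x$ and $\log_x$ for the exponential map and its inverse, and $\Gamma_x^y$ for parallel transport along the geodesic from $x$ to $y$. Convexity always means geodesic convexity. A differentiable function $F$ is \emph{$L$-smooth} if $\norm{\nabla F(y)-\Gamma_x^y\nabla F(x)}\le Ld(x,y)$ for all $x,y$. A convex $L$-smooth function satisfies
\begin{equation}\label{basic}
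F(x)+\ip{\nabla F(x)}{v}\le F(\exp_xv)\le F(x)+\ip{\nabla F(x)}{v}+\frac L2\norm v^2 ,
\end{equation}
and hence $\norm{\nabla F(x)}^2\le 2L(F(x)-\inf F)$.

The objective is denoted by $f$, its infimum by $f^*>-\infty$, and its possibly empty set of minimizers by $X^*$. An oracle call at $x$ returns $f(x)$ and $\nabla f(x)$, or a subgradient in the nonsmooth case. Geometric operations are free. Given the initial point $x_0$, the \emph{sublevel radius} is
\[
\sup\{\dist(x,X^*): f(x)\le f(x_0)\}.
\]

\subsection{Comparison Estimates}

The function $\frac12d(\cdot,u)^2$ has gradient $-\log_xu$ at $x$. By the Hessian comparison theorem \cite{Pet16}, its Hessian $H_u(x)$ satisfies, with $\varrho=kd(x,u)$,
\begin{equation}\label{comp}
I\preceq H_u(x)\preceq(\varrho\coth\varrho)\,I\preceq\bigl(1+\min\{\varrho,\varrho^2/3\}\bigr)I .
\end{equation}
The squared distance need not be globally smooth, so we regularize with
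\[
\psi_{u,r}(x):=\sqrt{r^2+d(x,u)^2}-r .
\]

\begin{lemma}\label{lem:geo}
\begin{enumerate}
\item[(i)] If the geodesic from $x$ to $y=\exp_xv$ lies in $B(u,\rho)$, then
\[
\norm{\log_yu-\Gamma_x^y(\log_xu-v)}\le\tfrac13k^2\rho^2\norm v .
\]
\item[(ii)] The function $\psi_{u,r}$ is convex and $(1/r+k)$-smooth, and $\norm{\nabla\psi_{u,r}}\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Along $\gamma(s)=\exp_x(sv)$, the covariant derivative of $\log_{\gamma(s)}u+s\gamma'(s)$ is $(I-H_u)\gamma'(s)$. Integrate over $[0,1]$ and use \eqref{comp}.

(ii) Put $S=\sqrt{r^2+d(x,u)^2}$ and $w=\log_xu$. The gradient is $-w/S$, and the Hessian is $H_u/S-w\otimes w/S^3$. By \eqref{comp}, the latter lies between $0$ and $(1+k\norm w)S^{-1}I$.
\end{proof}

\subsection{Lower Complexity Bounds}

In Euclidean spaces of large dimension, every deterministic first-order method needs $\Omega(\sqrt{L\Delta}/\ep)$ calls to reach $\norm{\nabla f}\le\ep$ on $L$-smooth convex functions with $f(x_0)-f^*\le\Delta$, whenever $L\Delta/\ep^2$ is large \cite{CDHS21}. The next theorem gives the effect of curvature.

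\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds for every deterministic first-order method on a hyperbolic space of curvature $-k^2<0$ and sufficiently large dimension.
\begin{enumerate}
\item[(i)] Let $k\Delta\ge\ep/c$ and $k\ep\le cL$. There is an $L$-smooth convex $f$ with $f(x_0)-f^*\le\Delta$ on which reaching $\norm{\nabla f}\le\ep$ takes at least $c\Delta\sqrt{Lk}\,\ep^{-3/2}$ calls.
\item[(ii)] Let $kD\ge12$ and $k\ep\le cL$. There is an $L$-smooth convex $f$ with sublevel radius at most $D$ on which reaching either $\norm{\nabla f}\le\ep$ or $f-f^*\le\ep D$ takes at least $c\sqrt{kD}\sqrt{LD/\ep}$ calls.
\item[(iii)] Let $kD\ge12$ and $kD\mu\le cL$. There is a $\mu$-strongly convex $f$, $L$-smooth on $B(x_0,2D)$ and minimized in $B(x_0,D)$, on which reaching $f-f^*\le\mu D^2$ takes at least $c\sqrt{kD}\sqrt{L/\mu}$ calls.
\item[(iv)] Let $kD\ge12$ and $\ep\le cM$. There are an $M$-Lipschitz convex $f$, minimized in $B(x_0,D)$, and a subgradient oracle for it, such that reaching $f-f^*\le\ep D$ takes at least $c\,kD\,M^2/\ep^2$ calls.
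\end{enumerate}
In each case, a dimension proportional to the stated number of calls suffices.
\end{theorem}

No assumption is made on where the method places its queries. The proof is in Section~\ref{sec:lower}.

\section{A Local Accelerated Method and Regularized Problems}\label{sec:local}

In this section and the next, $f$ is convex and $L$-smooth.

\subsection{Accelerated Descent on a Ball}

Algorithm~\ref{alg:descend} tries to decrease a function $F$ by a prescribed amount $\delta$. It uses a constant number of weight doublings, in fact only one, so its whole path has length $O(r)$. This keeps the error caused by curvature small.

\begin{algorithm}[ht]
\caption{Accelerated descent $\Descend(F,x_0,r,\delta)$}\label{alg:descend}
\begin{algorithmic}[1]
\State $N:=\lceil r\sqrt{6L/\delta}\rceil$, \ $a:=r^2/(N\delta)$, \ $h:=2a/N$, \ $v_0:=0$.
\For{$j=0,\ldots,N-1$}
\State $\tau_j:=1/(N+j+1)$, \ $y_j:=\exp_{x_j}(\tau_jv_j)$, \ $p_j:=(1-\tau_j)\Gamma_{x_j}^{y_j}v_j$.
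\State $g_j:=\nabla F(y_j)$, \ $x_{j+1}:=\exp_{y_j}(-hg_j)$, \ $v_{j+1}:=\Gamma_{y_j}^{x_{j+1}}(p_j-ag_j+hg_j)$.
\State \textbf{if} $F(x_{j+1})\le F(x_0)-\delta$ \textbf{then return} $x_{j+1}$.
\EndFor
\State \textbf{return} \textsf{none}.
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:descend}
Let $F$ be convex and $3L$-smooth, and let $kr\le1/120$. If $\Descend(F,x_0,r,\delta)$ returns \textsf{none}, then $F\ge F(x_0)-3\delta$ on $B(x_0,r)$.
\end{proposition}
\begin{proof}
Fix $u\in B(x_0,r)$ with $F(u)\le F(x_0)$. Put $A_j=(N+j)a$, so that
\[
A_0\delta=r^2,\qquad A_N=2A_0,\qquad \log_{y_j}x_j=-(a/A_j)p_j .
\]
Define $w_j=v_j-\log_{x_j}u$, $w_j'=p_j-\log_{y_j}u$, and
\[
E_j=2A_j\bigl(F(x_j)-F(u)+\delta\bigr)+2(N-j)a\delta+a^2\sum_{i<j}\norm{g_i}^2 .
\]
Since no point is returned, $F(x_j)>F(x_0)-\delta$. Thus all three terms of $E_j$ are nonnegative.

\emph{One iteration.} Apply convexity at $y_j$ to the points $x_j$ and $u$, with weights $A_j$ and $a$. This gives
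\[
A_{j+1}(F(y_j)-F(u))\le A_j(F(x_j)-F(u))+a\ip{g_j}{w_j'} .
\]
As $h\le1/(3L)$, \eqref{basic} gives $F(x_{j+1})\le F(y_j)-\frac h2\norm{g_j}^2$. Together with $A_{j+1}h\ge2a^2$, these inequalities yield
\begin{equation}\label{step}
\norm{w_j'-ag_j}^2+E_{j+1}\le\norm{w_j'}^2+E_j .
\end{equation}

\emph{Changing tangent spaces.} Consider the broken geodesic $x_0,y_0,x_1,y_1,\ldots$. As long as its length is at most $15r$, it lies in $B(u,16r)$. With $\beta=(16kr)^2/3$, Lemma~\ref{lem:geo} (i) then gives
\[
\norm{w_j'}\le\norm{w_j}+\beta d(x_j,y_j),\qquad
\norm{w_{j+1}}\le\norm{w_j'-ag_j}+\beta d(y_j,x_{j+1}).
\]
For $E\ge0$, the map $s\mapsto\sqrt{s^2+E}$ is increasing and $1$-Lipschitz on $[0,\infty)$. Also, $15\beta\le1/10$. Hence \eqref{step} implies
\begin{equation}\label{pot}
\sqrt{\norm w^2+E_j}\le\sqrt{d(x_0,u)^2+2A_0(F(x_0)-F(u))+4r^2}+\frac r{10}.
\end{equation}
This holds for $w=w_j$ if the length up to $x_j$ is at most $15r$, and for $w=w_j'$ if the length up to $y_j$ is at most $15r$.

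\emph{The length never exceeds $15r$.} Take $u=x_0$, so that the right-hand side of \eqref{pot} is less than $3r$. Let $\ell_i$ be the length up to $x_i$, and suppose that $\ell_j\le15r$. Then $\norm{v_i}\le3r+\ell_i$ for $i\le j$, and therefore
\[
\ell_{i+1}+3r\le(1+\tau_i)(\ell_i+3r)+h\norm{g_i}.
\]
We have $\prod_{i<N}(1+\tau_i)<2$. Moreover, $E_j\le9r^2$ and the Cauchy--Schwarz inequality give $\sum_{i<j}h\norm{g_i}\le6r$. Unrolling the recursion without the last term $h\norm{g_j}$ shows that the length up to $y_j$ is at most $2(3r+6r)-3r=15r$. So \eqref{pot} holds for $w_j'$, and \eqref{step} gives $E_{j+1}\le9r^2$. The same computation, now including $h\norm{g_j}$, gives $\ell_{j+1}\le15r$.

Return to a general $u$, and put $\lambda=(F(x_0)-F(u))/\delta$. Since $E_N\ge4\lambda r^2$, \eqref{pot} gives $2\sqrt\lambda\le\sqrt{5+2\lambda}+1/10$. This forces $\lambda<3$.
\end{proof}

\subsection{From Local Near-Optimality to a Small Gradient}

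Fix $\ep>0$ and a \emph{level} $i\ge1$, which stands for the regularization parameter $\sigma_0=L/4^i$. For $l=0,\ldots,i$, set
\begin{equation}\label{params}
\sigma_l=\frac{L}{4^{i-l}},\qquad \ep_l=\frac{\ep}{2^{l+1}},\qquad r_l=\frac{\ep_l}{\sigma_l},\qquad \delta_l=\frac{\ep_lr_l}{480}.
\end{equation}
Note that $\delta_{l-1}=16\delta_l$, and that $\Descend(\cdot,\cdot,r_l,\delta_l)$ makes at most $54\cdot2^{i-l}$ iterations.

\begin{algorithm}[ht]
\caption{Regularized refinement $\Refine(x,i,\ep)$}\label{alg:refine}
\begin{algorithmic}[1]
\State $F_0:=f+\ep_0\psi_{x,r_0}$, \ $x^1:=x$.
\For{$l=1,\ldots,i$}
\State $F_l:=F_{l-1}+\ep_l\psi_{x^l,r_l}$, \ $y:=x^l$.
\State Call $\Descend(F_l,y,r_l,\delta_l)$ repeatedly, replacing $y$ by each returned point,
\Statex \qquad until it returns \textsf{none} or $49$ calls have been made.
\State $x^{l+1}:=y$.
\EndFor
\State \textbf{return} $x^{i+1}$.
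\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:refine}
\begin{enumerate}
\item[(i)] $\Refine(x,i,\ep)$ makes $O(2^i)$ oracle calls, and its output $x^+$ satisfies $f(x^+)\le f(x)$.
\item[(ii)] If $kr_0\le1/120$ and $\Descend(f,x,r_0,\delta_0)$ returns \textsf{none}, then $\norm{\nabla f(x^+)}\le\ep$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The costs of the stages form a geometric series. We also have $f\le F_i$, $F_0(x^1)=f(x)$, and $F_l(x^{l+1})\le F_l(x^l)=F_{l-1}(x^l)$.

(ii) By Lemma~\ref{lem:geo} (ii), each $F_l$ is convex and has smoothness constant at most $L+\sum_j\sigma_j(1+kr_j)\le3L$. We prove by induction that
\begin{equation}\label{gap}
F_l\ge F_l(x^{l+1})-3\delta_l\quad\text{on }\MM .
\end{equation}
Proposition~\ref{prop:descend} gives $f\ge f(x)-3\delta_0$ on $B(x,r_0)$. For $d(x,y)\ge r_0$, convexity then gives $f(y)\ge f(x)-\ep_0d(x,y)/160$, whereas $\psi_{x,r_0}(y)\ge(\sqrt2-1)d(x,y)$. This proves \eqref{gap} for $l=0$.

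Suppose that \eqref{gap} holds for $l-1$. Then
\[
F_l\ge F_l(x^l)-48\delta_l+\ep_l\psi_{x^l,r_l}.
\]
Consequently, at most $48$ calls in stage $l$ return a point, and the last call, made at $x^{l+1}$, returns \textsf{none}. On the set $S=\{F_l\le F_l(x^l)\}$ we have $\psi_{x^l,r_l}\le r_l/10$, so $S\subset B(x^l,r_l/2)$. Since $x^{l+1}\in S$, it follows that $S\subset B(x^{l+1},r_l)$. Proposition~\ref{prop:descend} proves \eqref{gap} on $S$, and outside $S$ it is immediate.

Finally, $\sigma_i=L$, so \eqref{gap} gives $\norm{\nabla F_i(x^+)}^2\le18L\delta_i\le\ep_i^2$. By Lemma~\ref{lem:geo} (ii),
$\norm{\nabla f(x^+)}\le\ep_i+\sum_{l=0}^i\ep_l=\ep$.
\end{proof}

\section{Adaptive Methods}\label{sec:ada}

\subsection{Searching for the Regularization Parameter}

Algorithm~\ref{alg:ada} corrects its guess $\sigma_0=L/4^i$ in both directions. A large decrease of $f$ suggests that the regularization is too strong, so it is weakened, as in \cite{IF21}. A failed gradient test certifies, by Proposition~\ref{prop:refine}, that the ball is too large for the curvature, so the regularization is strengthened.

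\begin{algorithm}[ht]
\caption{Adaptive regularization $\AdaReg(x_0,\ep)$}\label{alg:ada}
\begin{algorithmic}[1]
\State $x:=x_0$, \ $i:=0$.
\While{$\norm{\nabla f(x)}>\ep$}
\If{$i=0$}
\State $x:=\exp_x(-\nabla f(x)/L)$, \ $i:=1$.
\ElsIf{$\Descend(f,x,r_0,\delta_0)$, with \eqref{params} at level $i$, returns a point $y$}
\State $x:=y$, \ $i:=i+1$.
\Else
\State $y:=\Refine(x,i,\ep)$.
\State \textbf{if} $\norm{\nabla f(y)}\le\ep$ \textbf{then return} $y$ \textbf{else} $i:=i-1$.
\EndIf
\EndWhile
\State \textbf{return} $x$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
Let $\Delta=f(x_0)-f^*$. Then $\AdaReg(x_0,\ep)$ returns a point $x$ with $\norm{\nabla f(x)}\le\ep$ and $f(x)\le f(x_0)$, and the number of oracle calls is
\[
O\left(1+\frac{\sqrt{L\Delta}}{\ep}+\frac{\Delta}{\ep^2}\sqrt{L\min\{L,k\ep\}}\right).
\]
\end{theorem}
\begin{proof}
The bound on $f(x)$ follows from Proposition~\ref{prop:refine} (i). Call a pass through the loop an \emph{ascent} if it increases $i$. A pass at level $i$ costs $O(2^i)$ calls. An ascent from level $i$ decreases $f$ by at least $4^i\ep^2/(1920L)$, also when $i=0$. Thus
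\begin{equation}\label{budget}
\sum_{\text{ascents}}4^i\le\frac{1920L\Delta}{\ep^2}.
\end{equation}
Charge every other pass at level $i$ to the latest ascent from $i-1$ to $i$. No ascent is charged twice. Hence the algorithm terminates, at a total cost of $O(1+\sum_{\text{ascents}}2^i)$.

Let $i_*$ be the largest integer $i\ge0$ with $4^i\le L/(60k\ep)$. Put $i_*=0$ if there is none, and $i_*=\infty$ if $k=0$. At the levels $1\le i\le i_*$ we have $kr_0\le1/120$, so by Proposition~\ref{prop:refine} (ii) the index is never decreased from such a level. There is therefore at most one ascent from each level $i<i_*$. By \eqref{budget}, these ascents contribute $O(\sqrt{L\Delta}/\ep)$. The remaining ascents contribute at most $2^{-i_*}\cdot1920L\Delta/\ep^2$. The result follows from $2^{-i_*}\le\min\{1,16\sqrt{k\ep/L}\}$.
\end{proof}

\begin{corollary}\label{cor:tight}
Let $L\Delta/\ep^2$ exceed a sufficiently large absolute constant. Over all Hadamard manifolds with curvature in $[-k^2,0]$ and all $L$-smooth convex functions with initial gap at most $\Delta$, the deterministic oracle complexity of reaching $\norm{\nabla f}\le\ep$ is \eqref{main}.
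\end{corollary}
\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. The first term of \eqref{main} is necessary in Euclidean space. Put $k'=\min\{k,cL/\ep\}$, with $c$ from Theorem~\ref{thm:lower}. Up to a constant, the second term is the first one multiplied by $\sqrt{k'\Delta/\ep}$. If $k'\Delta<\ep/c$, it is dominated by the first. Otherwise, apply Theorem~\ref{thm:lower} (i) with curvature $-(k')^2$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:upper} does not require a minimizer, so it applies to the scaling problems of \cite{BFG19}. There, $f$ is the function $g\mapsto\log\norm{\pi(g)v}$ on a symmetric space whose curvature is bounded by an absolute constant. It is convex and $2N(\pi)^2$-smooth, where $N(\pi)$ is the weight norm, and its gradient is the moment map. For a vector $v$ of positive capacity, $\Delta=\log(\norm v/\operatorname{cap}v)$. The first-order method of \cite{BFG19} takes $O(N(\pi)^2\Delta\ep^{-2})$ iterations. In exact arithmetic, $\AdaReg$ takes $O(1+N(\pi)\sqrt\Delta\,\ep^{-1}+N(\pi)\Delta\ep^{-3/2})$ evaluations of $f$ and of the moment map.
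\end{remark}

\subsection{Restarting under Error Bounds}

Following the restart rule of \cite{IF21}, let $x^{(0)}=x_0$ and
\begin{equation}\label{restart}
\ep^{(s)}=\tfrac12\|\nabla f(x^{(s)})\|,\qquad x^{(s+1)}=\AdaReg(x^{(s)},\ep^{(s)}).
\end{equation}
This scheme uses no parameter other than $L$.

\begin{corollary}\label{cor:restart}
Suppose that the sublevel radius is at most $D$, and let $\zeta=1+kD$.
\begin{enumerate}
\item[(i)] The scheme \eqref{restart} finds $x$ with $\norm{\nabla f(x)}\le\ep$ and $f(x)-f^*\le\ep D$ within $O(1+\sqrt{\zeta LD/\ep})$ calls.
\item[(ii)] If also $f(x)-f^*\ge\frac\mu2\dist(x,X^*)^2$ whenever $f(x)\le f(x_0)$, the number of calls is
$O\bigl(1+\sqrt{L/\mu}\,[\sqrt\zeta+\log(2+\mu D/\ep)]\bigr)$.
\end{enumerate}
\end{corollary}
\begin{proof}
All $x^{(s)}$ lie in the initial sublevel set, and $\ep^{(s+1)}\le\ep^{(s)}/2$. Only restarts with $\ep^{(s)}>\ep/2$ are needed. Put $\Delta_s=f(x^{(s)})-f^*$. Since $2(\ep^{(s)})^2\le L\Delta_s$, the constant term in Theorem~\ref{thm:upper} can be dropped, and restart $s$ costs
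\[
O\left(\sqrt{L\Delta_s}/\ep^{(s)}+\Delta_s\sqrt{Lk}\,(\ep^{(s)})^{-3/2}\right).
\]
Convexity gives $\Delta_s\le2\ep^{(s)}\dist(x^{(s)},X^*)\le2\ep^{(s)}D$. The cost is thus $O(\sqrt{\zeta LD/\ep^{(s)}})$, and summing proves (i).

For (ii), the restarts with $\ep^{(s)}\ge\mu D$ cost $O(\sqrt{\zeta L/\mu})$ in total, by the same estimate. There are $O(\log(2+\mu D/\ep))$ others. For these, the growth condition gives $\Delta_s\le8(\ep^{(s)})^2/\mu$, so each costs $O(\sqrt{L/\mu}+\sqrt{Lk\ep^{(s)}}/\mu)$. The second terms sum to $O(\sqrt{kDL/\mu})$.
\end{proof}

Theorem~\ref{thm:lower} (ii) shows that the bound in (i) is optimal up to an absolute constant when $kD\ge12$ and $k\ep\le cL$.

\section{Proof of the Lower Bounds}\label{sec:lower}

We work with curvature $-1$ and rescale at the end. Use the half-space model $\{(z,t):z\in\RR^m,\ t>0\}$ with metric $(|dz|^2+dt^2)/t^2$, where $|\cdot|$ is the Euclidean norm. Then
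\begin{equation}\label{cosh}
\cosh d\bigl((z,t),(z',t')\bigr)=\frac{|z-z'|^2+t^2+t'^2}{2tt'} .
\end{equation}
Along a unit-speed geodesic, write $v=\dot z/t$ and $\tau=\dot t/t$. Then $|v|^2+\tau^2=1$, and the geodesic equations read
\begin{equation}\label{geod}
\dot v=\tau v,\qquad\dot\tau=-|v|^2 .
\end{equation}

The minimizer of our functions lies at height $e^{-R}$ above a hidden point $z^*$. Each unit of distance gained towards it requires a constant factor of further Euclidean accuracy in $z^*$.

\subsection{Hiding the Minimizer}

Fix $\theta\in(0,1/2]$ and $R\ge9$, and put
\[
q=1-\theta,\qquad N=\lfloor R/(8\theta)\rfloor,\qquad n=N+\lceil1/\theta\rceil,\qquad m\ge n+N+1 .
\]
Let $s\in\RR^n$ have entries $s_i=\sqrt\theta\,q^{i-1}$. Then $|s|\le1$, and
\begin{equation}\label{tail}
\sum_{i>j}s_i^2=q^{2j}\,\frac{1-q^{2(n-j)}}{1+q}\ge\frac{q^{2j}}4\qquad(0\le j\le N).
\end{equation}
For an $m\times n$ matrix $U$ with orthonormal columns $u_1,\ldots,u_n$, set
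\[
z^*=Us,\qquad t^*=e^{-R},\qquad x^*=(z^*,t^*),\qquad x_0=(0,1).
\]
By \eqref{cosh}, $d(x_0,x^*)\le R+1$.

Call a family of oracles indexed by $U$ a \emph{chain} if it has the following property for each $j\le N$: whenever $\ip{u_l}{z}=0$ for all $l\ge j$, the answer at $(z,t)$ is determined by $(z,t)$ and $u_1,\ldots,u_j$.

\begin{lemma}\label{lem:hide}
For every chain and every deterministic method making at most $N$ calls, there is $U$ for which the output $x$ satisfies $\log\cosh d(x,x^*)>R/2$.
\end{lemma}
\begin{proof}
We may assume that exactly $N$ calls are made. When the $j$-th query $(z_j,t_j)$ arrives, choose a unit vector $u_j$ orthogonal to $z_1,\ldots,z_j$ and $u_1,\ldots,u_{j-1}$. All later columns will also be orthogonal to $z_j$, so the answer is now determined. After the output $x=(z,t)$ is produced, choose the remaining columns orthogonal to $z_1,\ldots,z_N$, to $z$, and to the previous columns. The bound on $m$ makes these choices possible.

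By \eqref{tail}, $|z-z^*|\ge q^N/2\ge e^{-2\theta N}/2\ge e^{-R/4}/2$. By \eqref{cosh}, $\cosh d(x,x^*)\ge|z-z^*|/t^*$. Hence $\log\cosh d(x,x^*)\ge3R/4-\log2>R/2$.
\end{proof}

\subsection{The Smooth Instance}

The next lemma is the lifting step. The function $\log t$ is concave, but this can be compensated by a term that depends on $z$ only through a Euclidean quadratic.

\begin{lemma}\label{lem:lift}
Let $0<\eta\le1/2$, let $A$ be symmetric with $2\eta I\preceq A\preceq I$, and put $Q(z)=\ip{A(z-z^*)}{z-z^*}$. Then
\begin{equation}\label{hard}
f(z,t)=\frac12\log\left(1+\frac{Q(z)}{t^2}\right)+\eta\log\cosh\left(\log\frac t{t^*}\right)
\end{equation}
is convex and $3$-smooth. Moreover, $f(x^*)=0$ and $f(x)\ge\eta\log\cosh d(x,x^*)$ for all $x$.
\end{lemma}
\begin{proof}
Along a unit-speed geodesic, put
\[
w=Q(z)/t^2,\qquad p=\ip{A(z-z^*)}{v}/t,\qquad b=\ip{Av}{v}.
\]
Then $p^2\le wb$ and $2\eta|v|^2\le b\le|v|^2$. By \eqref{geod}, $\dot w=2(p-w\tau)$ and $\dot p=b$. So $\Phi=\frac12\log(1+w)$ satisfies $\dot\Phi=(p-w\tau)/(1+w)$ and
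\begin{equation}\label{hess}
\ddot\Phi=\frac{b+w|v|^2}{1+w}+\frac{2(w\tau-p)(\tau+p)}{(1+w)^2}.
\end{equation}
The first term lies in $[b,1]$. The second vanishes if $w=0$. If $w>0$, apply $XY\ge-(X-Y)^2/4$ to $X=w\tau-p$ and $Y=w(\tau+p)$. This shows that the second term is at least $-p^2/(2w)\ge-b/2$. The Cauchy--Schwarz inequality gives $|w\tau-p|\le\sqrt{w^2+w}$ and $|\tau+p|\le\sqrt{1+w}$, so this term is also at most $2\sqrt w/(1+w)\le1$. Hence
\[
\eta|v|^2\le b/2\le\ddot\Phi\le2 .
\]
Put $\ell=\log(t/t^*)$. By \eqref{geod}, the second derivative of $\eta\log\cosh\ell$ is $\eta(\tau^2/\cosh^2\ell-|v|^2\tanh\ell)$, which lies in $[-\eta|v|^2,\eta]$. Thus $0\le\ddot f\le3$.

For the last claim, put $\nu=|z-z^*|^2/t^2$. By \eqref{cosh},
\[
\cosh d(x,x^*)=\cosh\ell+\tfrac12\nu e^\ell\le(1+\nu)\cosh\ell .
\]
Concavity of the logarithm gives $\Phi\ge\frac12\log(1+2\eta\nu)\ge\eta\log(1+\nu)$, and the claim follows.
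\end{proof}

\begin{proposition}\label{prop:smooth}
Let $\eta=\theta^2/16$. There is a chain of convex $3$-smooth functions $f$ with $f^*=f(x^*)=0$, $f(x_0)\le\eta(R+2)$, and sublevel radius at most $R+3$. The output in Lemma~\ref{lem:hide} satisfies $f(x)>\eta R/2$ and $\norm{\nabla f(x)}>\eta/2$.
\end{proposition}
\begin{proof}
With $\xi=U^\top z-s$, take in \eqref{hard}
\[
Q(z)=\frac14\Bigl(\theta\xi_1^2+\sum_{i=1}^{n-1}(\xi_{i+1}-q\xi_i)^2\Bigr)+|(I-UU^\top)z|^2 .
\]
The corresponding matrix satisfies $A\preceq I$, because $\theta+(1+q)^2\le4$. Put $e_i=\xi_{i+1}-q\xi_i$. Then $\xi_i=q^{i-1}\xi_1+\sum_{j<i}q^{i-1-j}e_j$, so
\[
|\xi|\le|\xi_1|/\sqrt\theta+|e|/\theta,\qquad|\xi|^2\le2(\theta\xi_1^2+|e|^2)/\theta^2 .
\]
Therefore $A\succeq(\theta^2/8)I=2\eta I$, and Lemma~\ref{lem:lift} applies.

Since $s_{i+1}=qs_i$, we have $e_i=\ip{u_{i+1}-qu_i}{z}$. If $\ip{u_l}{z}=0$ for all $l\ge j$, then $Q(z)$ and its gradient involve only $z$ and $u_1,\ldots,u_j$. The family is thus a chain.

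From $Q(0)=4\eta$ we get $f(x_0)\le\eta(R+2)$. On the sublevel set, $\log\cosh d(x,x^*)\le R+2$, so $d(x,x^*)\le R+3$.

For the output $x$, put $\rho=d(x,x^*)$. Then $f(x)\ge\eta\log\cosh\rho>\eta R/2$, and in particular $\rho>4$. By convexity, $\norm{\nabla f(x)}\ge f(x)/\rho\ge\eta(\rho-\log2)/\rho>\eta/2$.
\end{proof}

\subsection{The Lipschitz Instance}

Here we use the distance to $x^*$ directly. Its gradient would reveal all hidden columns of $U$, so we add kinks that allow the oracle to cancel those components.

\begin{proposition}\label{prop:lip}
Let $\eta=\sqrt\theta/32$. There is a chain of subgradient oracles for convex $2$-Lipschitz functions $f$ with $f(x^*)=0$ and $f(x)\ge\eta\log\cosh d(x,x^*)$.
\end{proposition}
\begin{proof}
\emph{The function.} Write $\xi=U^\top z$ and $\omega_{il}=\min\{\theta/4,\sqrt\theta\,q^{l-i}\}$. Define
\[
G_i(z)=\frac12\Bigl(\frac{s_i}2-\xi_i+\sum_{l>i}\omega_{il}|\xi_l|\Bigr),\qquad G=\max\{0,G_1,\ldots,G_n\},
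\]
\[
f(z,t)=\eta\log\cosh d(x,x^*)+\arsinh\frac{G(z)}t .
\]
As $\sum_{l>i}\omega_{il}^2\le1$, each $G_i$ is a maximum of affine functions whose slopes have norm at most $1$. As $\sum_{l>i}\omega_{il}s_l\le s_i/4$, we have $G_i(z^*)\le-s_i/8$. Hence $G(z^*)=0$ and $f(x^*)=0$.

Let $\lambda(z)$ be affine with slope of norm at most $1$, and put $y=\lambda(z)/t$. Along a unit-speed geodesic, \eqref{geod} gives $\ddot y=y$ and $\dot y^2\le1+y^2$. Thus $\arsinh y$ is $1$-Lipschitz. Its second derivative is $y(1+y^2-\dot y^2)(1+y^2)^{-3/2}$, which is nonnegative where $y\ge0$. So $\max\{0,\arsinh y\}$ is convex. The second term of $f$ is a maximum of such functions, and $\log\cosh d(\cdot,x^*)$ is convex and $1$-Lipschitz. It follows that $f$ is convex and $2$-Lipschitz.

\emph{The oracle.} Given $(z,t)$, let $j\ge1$ be the least index with $\xi_l=0$ for all $l\ge j$. If $j>N$, return any subgradient. Otherwise $G_l(z)=s_l/4$ for all $l\ge j$, so $G(z)=G_i(z)>0$ for some $i\le j$. Take the least such $i$.

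Put $S^2=t^2+|z-z^*|^2$. By \eqref{tail}, $S\ge q^{j-1}/2$. Since $G_i$ is $1$-Lipschitz and $G_i(z)-G_i(z^*)\ge s_i/8$, also $S\ge s_i/8$. Moreover, $t^2+G(z)^2\le S^2$. For $l>j$, the numbers
\[
b_l:=\frac{2\eta s_l\sqrt{t^2+G(z)^2}}{S^2+(t^*)^2}
\]
therefore satisfy
\[
0\le b_l\le\frac{2\eta s_l}S\le2\eta\min\{2\sqrt\theta,8q^{l-i}\}=\frac{\omega_{il}}2 .
\]
Form an affine function $\lambda$ from $G_i$ as follows. Linearize the absolute values with $l\le j$ at $z$, using $\operatorname{sign}0=0$, and give slope $b_l$ to the coordinate $\xi_l$ for each $l>j$. Then $\lambda\le G$ and $\lambda(z)=G(z)>0$. Hence the gradient of
\[
\eta\log\cosh d(\cdot,x^*)+\arsinh(\lambda/t)
\]
at $(z,t)$ is a subgradient of $f$, and the oracle returns it. By \eqref{cosh}, the partial derivative in the direction $u_l$, $l>j$, is
\[
-\frac{2\eta s_l}{S^2+(t^*)^2}+\frac{b_l}{\sqrt{t^2+G(z)^2}}=0 .
\]
The other components and the function value depend only on $(z,t)$ and $u_1,\ldots,u_j$. Thus the family is a chain.
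\end{proof}

\subsection{Choice of the Parameters}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Multiplying the metric by $k^2$ changes the curvature $-k^2$ to $-1$. It replaces $(\Delta,D,\ep,L,\mu,M)$ by $(\Delta,kD,\ep/k,L/k^2,\mu/k^2,M/k)$, and the statements are invariant under this change. So let $k=1$. In each case below, Lemma~\ref{lem:hide} shows that more than $R/(8\theta)$ calls are needed, and dimension $O(R/\theta)$ suffices. A small enough $c$ ensures $\theta\le1/2$ and $R\ge9$.

In (i)--(iii), let $f$ be as in Proposition~\ref{prop:smooth}, so that $\theta=4\sqrt\eta$. In (ii)--(iv), take $R=D-3\ge3D/4$.

(i) Use $\frac L3f$ with $\eta=6\ep/L$ and $R=\Delta/(2\ep)-2$. The initial gap is at most $\Delta$, and the gradient norm at the output exceeds $\ep$. Here $R/\theta=\Omega(\Delta\sqrt L\,\ep^{-3/2})$.

(ii) Use $\frac L3f$ with $\eta=8\ep/L$. At the output, the gradient norm exceeds $\ep$, and the gap exceeds $L\eta R/6\ge\ep D$. Here $R/\theta=\Omega(D\sqrt{L/\ep})$.

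(iii) Take $\eta=16\mu D/L$ and use
\[
F=\frac L4f+\frac\mu2d(\cdot,x_0)^2 .
\]
The added term does not depend on $U$, so the family is still a chain. By \eqref{comp}, $F$ is $\mu$-strongly convex, and its Hessian on $B(x_0,2D)$ is at most $3L/4+\mu(1+2D)\le L$. Since $x^*$ minimizes $f$, the minimizer of $F$ is no farther from $x_0$ than $x^*$ is, and $\min F\le F(x^*)\le\mu D^2/2$. At the output, $F>L\eta R/8\ge3\mu D^2/2$. Here $R/\theta=\Omega(\sqrt{DL/\mu})$.

(iv) Use $\frac M2f$ with $f$ from Proposition~\ref{prop:lip} and $\eta=16\ep/(3M)$, so that $\theta=1024\eta^2$. The gap at the output exceeds $M\eta R/4\ge\ep D$. Here $R/\theta=\Omega(DM^2/\ep^2)$.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have determined, up to absolute constants, the deterministic first-order complexity of making the gradient small on Hadamard manifolds with a lower curvature bound. The optimal method regularizes at a scale that it finds by guessing and checking. The lower bounds show that the problem cannot be solved faster than by paying a full Euclidean price for every stretch of length $1/k$. This accounts for the factors $\sqrt\zeta$ and $\zeta$ in the known upper bounds.

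Some questions remain. Our lower bounds concern deterministic methods in high dimension, and they say nothing about the special functions that arise in scaling problems. Our upper bounds assume that $L$ is known. Corollary~\ref{cor:restart} is stated in terms of the sublevel radius. For smooth problems in which only the initial distance is bounded, Theorem~\ref{thm:lower} still applies, but the known upper bounds match it only up to logarithmic factors.

\end{document}
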